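\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tcolorbox,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\artanh}{artanh}

\title{All Pivots at Once:\\ Banaszczyk's Theorem in Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Any $n$ vectors of Euclidean norm at most one can be given random signs so that their sum is $O(1)$-subgaussian. This is the distributional form of Banaszczyk's vector balancing theorem. The known efficient samplers, starting with the Gram-Schmidt walk, take $\Omega(n)$ sequential steps in the worst case.

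We give a sampler that uses $O(\log^2 n)$ rounds, each solving one linear system. Consequently, Banaszczyk's theorem for arbitrary symmetric convex bodies has a randomized algorithm of polylogarithmic depth and polynomial work. The subgaussian parameter is any constant above $2$. The sampler also preserves any prescribed marginals and satisfies every Chernoff bound for independent rounding, up to a constant factor in the exponent. Both guarantees come from a single large deviation inequality.
\end{abstract}

\section{Introduction}

Let $A$ be a real $m\times n$ matrix with columns $v_1,\dots,v_n$. A \emph{coloring} is a vector $x\in\{-1,1\}^n$, and the vector balancing problem asks for a coloring for which $Ax=\sum_j x(j)v_j$ is small. When $A$ is an incidence matrix and size is measured in $\ell_\infty$, this is the discrepancy of a set system. In rounding applications one is also given a fractional point $x_0\in[-1,1]^n$ and wants $A(x-x_0)$ to be small.

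The two classical tools have different strengths. Independent rounding is completely parallel and obeys Chernoff bounds, but its error grows with the number of vectors. The partial coloring method \cite{Spe85,Ban10,LM15} avoids this growth and has only $O(\log n)$ stages. However, its analysis pays for each stage separately, which loses logarithmic factors.

\paragraph{Banaszczyk's Method.} The following theorem has no such loss. We write $\gamma_m$ for the standard Gaussian measure on $\R^m$, and $\|\cdot\|$ for the Euclidean or operator norm.

\begin{theorem}[\cite{Ban98}]\label{thm:bana}
If $\|v_j\|\le1$ for all $j$ and $K\subseteq\R^m$ is a convex body with $\gamma_m(K)\ge1/2$, then $Ax\in5K$ for some coloring $x$.
\end{theorem}

Call a random vector $Y$ \emph{$\sigma$-subgaussian} if $\E e^{\ip uY}\le e^{\sigma^2\|u\|^2/2}$ for all $u$. Dadush, Garg, Lovett and Nikolov \cite{DGLN19} showed that Theorem~\ref{thm:bana} is equivalent, up to constants, to the existence of subgaussian roundings. We need the following consequence of Talagrand's majorizing measure theorem.

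\begin{theorem}[\cite{Tal87,DGLN19}]\label{thm:tal}
There is an absolute constant $C$ such that $\E\|Y\|_K\le C\sigma$ whenever $Y$ is $\sigma$-subgaussian and $K$ is a symmetric convex body with $\gamma_m(K)\ge1/2$.
\end{theorem}

Bansal, Dadush, Garg and Lovett \cite{BDGL18} gave the first efficient $O(1)$-subgaussian sampler, the Gram-Schmidt walk. Harshaw, S\"avje, Spielman and Zhang \cite{HSSZ24} sharpened its analysis and applied it to experimental design. Kulkarni, Reis and Rothvoss \cite{KRR24} found an online sampler, and Aden-Ali \cite{Ade26} found one that runs in linear time.

For the cube, Theorem~\ref{thm:bana} has since been surpassed. Guo, Fang and Lu proved the Koml\'os conjecture \cite{GFL26a} (see also \cite{KL26}), and efficient algorithms followed \cite{GFL26b,AC26}. Those algorithms are designed for $\ell_\infty$ and take the rows as input. A subgaussian sampler serves all the bodies in Theorem~\ref{thm:tal} at once, without seeing them.

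All these subgaussian samplers are sequential. The Gram-Schmidt walk follows a single pivot and is guaranteed to fix only one sign per step. Its analysis relies on this, since it charges the variance to a chain of subspaces traced out by that pivot. The online samplers likewise choose each sign after seeing the previous ones. It is natural to ask whether Banaszczyk's bound requires this sequential dependence.

\subsection{Main Result}

We show that it does not. We work with exact arithmetic and standard Gaussian samples; finite precision is treated in Section~\ref{sec:impl}.

\begin{theorem}\label{thm:main}
Let $0<\eps\le1/2$ and $0<\beta\le1$, and put
\[
\kappa=\frac{1-\eps}{(1+\beta^2)^2}.
\]
There is a randomized algorithm that takes a matrix $A$ with columns of norm at most $\beta$ and a point $x_0\in[-1,1]^n$, and outputs a coloring $X$ with the following properties.
\begin{enumerate}
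\item[(i)] $\E X=x_0$.
\item[(ii)] Let $X'$ be a coloring with independent coordinates and mean $x_0$. For all $u\in\R^m$ and $b\in\R^n$,
\begin{equation}\label{eq:main}
\log\E\,e^{\ip u{A(X-x_0)}+\ip b{X-x_0}}\ \le\ \frac{\|u\|^2}{2\kappa}+\kappa\log\E\,e^{\ip b{X'-x_0}/\kappa}.
\end{equation}
\item[(iii)] For every $0<\zeta\le1/2$, with probability at least $1-\zeta$ the algorithm stops after $O_\eps(\log(2n)\log(n/\zeta))$ rounds. Each round solves one $n\times n$ linear system.
\end{enumerate}
\end{theorem}

Taking $\beta=1$ and $b=0$ shows that $A(X-x_0)$ is $2(1-\eps)^{-1/2}$-subgaussian. Matrix inversion has depth $O(\log^2n)$ \cite{Csa76}. Hence, once $A^TA$ is computed, the algorithm has depth $O(\log^4n)$ and polynomial work with high probability. To our knowledge, this is the first $O(1)$-subgaussian sampler of polylogarithmic depth.

No rounding satisfies \eqref{eq:main} with $\kappa>1/(1+\beta^2)$. To see this, take $m=n=1$, $A=\beta$ and $x_0=0$, and compare the second-order terms. Our constant is therefore asymptotically optimal as $\beta,\eps\to0$.

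The theorem does not improve the existential bounds for the Koml\'os or Steinitz problems. It also falls short of a stronger goal, an algorithm for the criterion of \cite{GFL26a} for arbitrary convex bodies. We return to this in Section~\ref{sec:open}.

\paragraph{Related ideas.} Our walk is a mean-field version of Eldan's stochastic localization \cite{Eld13}, applied to the measure on colorings with weight $e^{-\|Ax\|^2/2}$. Localization with approximate means is used for sampling in \cite{EMS22}, and localization is used for parallel sampling in \cite{AHL23}. We make no claim to sample from this measure.

Charging variance to $1-x(j)^2$ is an idea from \cite{BDG19,BDGL18}. Regularized potentials for discrepancy appear in \cite{BLV22,PV23}, and ridge-type covariance bounds in \cite{HSSZ24}. Bansal \cite{Ban19} combined iterated rounding with Bernstein-type concentration. The entropy term in our bound is related to entropic independence \cite{AJK22}. The new ingredients here are the potential in Section~\ref{sec:round} and a determinant inequality that lets all coordinates take large steps together.

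\subsection{Other Results}

In the following corollaries $X$ is the output of Theorem~\ref{thm:main}.

\paragraph{Convex bodies.} The first consequence is a parallel form of Theorem~\ref{thm:bana}.

\begin{corollary}\label{cor:body}
Let $\beta=1$ and $\eps=1/2$. There is an absolute constant $c$ such that $\Pr[A(X-x_0)\in cK]\ge1/2$ for every symmetric convex body $K$ with $\gamma_m(K)\ge1/2$. The same holds for every convex body with $\gamma_m(K)\ge3/4$.
\end{corollary}

\paragraph{Concentration in all directions.} The same coloring can replace independent rounding in packing problems and in experiments with unequal assignment probabilities.

\begin{corollary}\label{cor:chernoff}
Let $Z=(\one+X)/2$, $w\in[0,1]^n$ and $\mu=\E\ip wZ$. For every $t>0$,
\[
\Pr[\ip wZ\ge(1+t)\mu]\le\left(\frac{e^t}{(1+t)^{1+t}}\right)^{\kappa\mu}.
\]
If $x_0\in(-1,1)^n$ and $D_0=\diag(1-x_0(j)^2)$, then also
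$\operatorname{Cov}(X)\preceq\kappa^{-1}(D_0^{-1}+A^TA)^{-1}$.
\end{corollary}

\paragraph{Choosing one vector from each set.} The reduction used in \cite{BDGL18} for this generalization can also be run in parallel.

\begin{corollary}\label{cor:sets}
Let $S_1,\dots,S_n$ be finite subsets of the Euclidean unit ball. Suppose each $S_i$ carries a probability distribution with mean $\bar s_i$, whose probabilities are multiples of $2^{-L}$. With $L$ calls to the algorithm one can sample $s_i\in S_i$ with these marginals so that $\sum_i(s_i-\bar s_i)$ is $O(1)$-subgaussian.
\end{corollary}

\subsection{Organization of the Paper}

Section~\ref{sec:alg} describes the algorithm. Section~\ref{sec:analysis} proves Theorem~\ref{thm:main}, with an overview in Section~\ref{sec:ideas}. The corollaries are proved in Section~\ref{sec:apps}.

\section{Algorithm Description: The Resolvent Walk}\label{sec:alg}

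Coordinates with $|x_0(j)|=1$ keep their value and contribute nothing to either side of \eqref{eq:main}. We delete them and assume $x_0\in(-1,1)^n$. Put $G=A^TA$, and for $x\in(-1,1)^n$ define
\[
D(x)=\diag(1-x(j)^2),\qquad \Sigma(x)=(D(x)^{-1}+G)^{-1},\qquad B(x)=D(x)^{-1}\Sigma(x)=(I+GD(x))^{-1}.
\]

The $j$-th column of $\Sigma(x)$ is a regularized Gram-Schmidt direction with pivot $j$. It moves coordinate $j$ and uses the other coordinates to cancel much of the resulting change in $Ax$. Our walk adds up all $n$ of these directions with independent Gaussian coefficients. It stays in the open cube until one final rounding step.

The parameters are
\[
\rho=\frac\eps8,\qquad \eta=\frac{\eps^2}{512\log(40000\,n/\eps^2)},\qquad \tau=e^{-16/\eps}.
\]
We also write $p_j(x)=(1-|x(j)|)/2$.

\begin{tcolorbox}
\textbf{Algorithm description:}\\
Input: a matrix $A$ with columns of norm at most $\beta$, and $x_0\in(-1,1)^n$.\\
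Output: a coloring $X$.
\begin{enumerate}
\item Set $t=0$.
\item While $\sum_jp_j(x_t)>\tau$, perform the following round.
\begin{enumerate}
\item Sample $g\sim N(0,I_n)$ and compute $r=\sqrt\eta\,B(x_t)g$.
\item If $\|r\|_\infty\le\rho$, set $x_{t+1}=x_t+D(x_t)r$. Otherwise set $x_{t+1}=x_t$.
\item Increase $t$ by one.
\end{enumerate}
\item Let $z=\operatorname{sign}(x_t)$. Sample $J\in\{0,1,\dots,n\}$ with $\Pr[J=j]=p_j(x_t)$ for $j\ge1$. Output $z$ if $J=0$, and otherwise output $z$ with coordinate $J$ flipped.
\end{enumerate}
\end{tcolorbox}

\section{Algorithm Analysis}\label{sec:analysis}

\subsection{Preliminaries}

For $x\in(-1,1)$ and $y\in[-1,1]$, let
\[
\kl(y\|x)=\frac{1+y}2\log\frac{1+y}{1+x}+\frac{1-y}2\log\frac{1-y}{1-x}.
\]
This is the relative entropy between random signs with means $y$ and $x$. Its derivative in $y$ is $\artanh y-\artanh x$. It follows that
\begin{equation}\label{eq:legendre}
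\max_{y\in[-1,1]}\{\lambda y-\kl(y\|x)\}=\log(\cosh\lambda+x\sinh\lambda),
\end{equation}
with the maximum attained when $\artanh y=\artanh x+\lambda$.

For $M\succeq0$ and $g\sim N(0,I)$, completing the square gives
\begin{equation}\label{eq:gauss}
\E\,e^{\ip cg-g^TMg/2}=\frac{e^{c^T(I+M)^{-1}c/2}}{\sqrt{\det(I+M)}}\le\frac{e^{\|c\|^2/2}}{\sqrt{\det(I+M)}}.
\end{equation}

Put $\kappa_0=(1+\beta^2)^{-2}\in[1/4,1]$, so that $\kappa=(1-\eps)\kappa_0$. The next lemma is where the column norms enter the analysis of a round.

\begin{lemma}\label{lem:matrix}
For every $x\in(-1,1)^n$, the matrix $B=B(x)$ has the following properties.
\begin{enumerate}
\item[(a)] Every row of $B$ has norm between $1/2$ and $2$.
\item[(b)] If $W=\diag(w_1,\dots,w_n)$ with all $w_j\ge0$, then
\[
\det(I+B^TWB)\ge\prod_j(1+\kappa_0w_j).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D=D(x)$ and $\Sigma=\Sigma(x)$. For $S\subseteq[n]$, the Schur complement formula gives $\Sigma_{SS}\succeq((\Sigma^{-1})_{SS})^{-1}$. By Hadamard's inequality,
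\begin{equation}\label{eq:minor}
\det B_{SS}=\frac{\det\Sigma_{SS}}{\det D_{SS}}\ge\prod_{j\in S}\frac1{1+D_{jj}G_{jj}}\ge(1+\beta^2)^{-|S|}.
\end{equation}
Taking $S=\{j\}$ proves the lower bound in (a).

For the upper bound, note that $0\prec\Sigma\preceq D\preceq I$ and $\Sigma^{-1}\succeq A^TA$. Hence $A\Sigma^2A^T\preceq A\Sigma A^T\preceq I$, so $\|A\Sigma\|\le1$. Since $B=I-G\Sigma$, its $j$-th row is $e_j^T-v_j^TA\Sigma$, which has norm at most $1+\beta\le2$.

For (b), expand in principal minors:
\[
\det(I+B^TWB)=\det(I+W^{1/2}BB^TW^{1/2})=\sum_{S\subseteq[n]}\det\big((BB^T)_{SS}\big)\prod_{j\in S}w_j.
\]
By the Cauchy--Binet formula and \eqref{eq:minor}, $\det((BB^T)_{SS})\ge(\det B_{SS})^2\ge\kappa_0^{|S|}$. Summing over $S$ finishes the proof.
\end{proof}

\subsection{Notation and Preliminary Observations}

Consider one round that starts at $x$ and ends at $x'$. Expectations in this subsection are conditional on $x$. Let $\mathcal R$ be the event $\|r\|_\infty>\rho$, on which the step is rejected.

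By Lemma~\ref{lem:matrix}(a), each $r(j)$ is a centered Gaussian with variance in $[\eta/4,4\eta]$. A union bound gives
\begin{equation}\label{eq:reject}
\Pr[\mathcal R]\le2n\,e^{-\rho^2/(8\eta)}\le\frac{\eps^2}{20000}.
\end{equation}
By the Cauchy--Schwarz inequality and the Gaussian fourth moment,
\begin{equation}\label{eq:tail}
\E[r(j)^2\one_{\mathcal R}]\le\sqrt{3\Pr[\mathcal R]}\ \E[r(j)^2]\le\frac\eps{80}\,\E[r(j)^2].
\end{equation}

An accepted step changes $x(j)$ by at most $\rho(1-x(j)^2)<1-|x(j)|$, so the walk stays in the open cube. The event $\mathcal R$ is invariant under $g\mapsto-g$, so $\E x'=x$.

It is convenient to let the rounds continue forever, and to write $T$ for the first time at which $\sum_jp_j(x_T)\le\tau$. Then $(x_t)$ is a bounded martingale and $T$ is a stopping time.

\subsection{Main ideas}\label{sec:ideas}

Define the rate function
\[
\mathcal I_x(y)=\sum_j\kl(y(j)\|x(j))+\frac12\|A(y-x)\|^2,\qquad y\in[-1,1]^n.
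\]
We think of $\kappa\mathcal I_x(y)$ as the cost, in logarithmic probability, of steering the rest of the walk from $x$ toward $y$. For a test vector $a\in\R^n$, the corresponding estimate of the log moment generating function is
\[
\Psi_a(x)=\max_{y\in[-1,1]^n}\{\ip ay-\kappa\,\mathcal I_x(y)\}.
\]
We will show that $e^{\Psi_a(x_t)}$ is a supermartingale for every $a$. No loss then accumulates over the rounds.

Let $y$ attain the maximum and put $\delta=y-x$. The gradient of $\Psi_a$ at $x$ is $\kappa\Sigma(x)^{-1}\delta$, and our step is $\sqrt\eta\,\Sigma(x)g$. The two matrices cancel, so the first-order change in the potential is $\kappa\sqrt\eta\ip\delta g$. This contributes $\kappa^2\eta\|\delta\|^2/2$ to the exponent, however large $\|A\|$ is.

The entropy term supplies a second-order decrease of about $(\kappa/2)\sum_j\delta(j)^2r(j)^2$. Its mean is at least $\kappa\kappa_0\eta\|\delta\|^2/2$. Since $\kappa<\kappa_0$, this would be enough for infinitesimal steps.

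For a small number of rounds we need $\eta$ of order $1/\log n$, and then the mean is not enough. The coordinates of $r$ may be strongly correlated, so the decrease need not be concentrated. We instead integrate the linear and quadratic terms together, using \eqref{eq:gauss}. Lemma~\ref{lem:matrix}(b) says that the resulting determinant is at least what it would be for independent coordinates of variance $\kappa_0\eta$.

The last step needs separate care. Rounding the coordinates independently could flip many aligned vectors and destroy the Gaussian tail. This is why Step 3 flips at most one.

\subsection{The Number of Rounds}

\begin{lemma}\label{lem:time}
For every $t\ge0$, we have $\Pr[T>t]\le(n/\tau)\,e^{-\eta t/10}$.
\end{lemma}

\begin{proof}
Fix a coordinate, and suppress its index in $x$, $x'$ and $r$. In an accepted step,
\[
1+x'=(1+x)\alpha_+,\qquad 1-x'=(1-x)\alpha_-,
\]
where $\alpha_+=1+(1-x)r$ and $\alpha_-=1-(1+x)r$. These are positive, with sum $2(1-xr)$ and difference $2r$. Therefore
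\[
(\sqrt{\alpha_+}-\sqrt{\alpha_-})^2\ge\frac{(\alpha_+-\alpha_-)^2}{2(\alpha_++\alpha_-)}\ge\frac{r^2}{1+\rho},
\]
and hence
\[
\frac{\sqrt{1-x'^2}}{\sqrt{1-x^2}}=\sqrt{\alpha_+\alpha_-}\le1-xr-\frac{r^2}{2(1+\rho)}.
\]

In a rejected step the ratio is $1$. The linear term has mean zero on $\mathcal R^c$ by symmetry. By \eqref{eq:tail}, $\E[r^2\one_{\mathcal R^c}]\ge0.99\,\eta/4$. Since $\rho\le1/16$, the expected ratio is at most $1-\eta/10$.

Finally, $p_j(x)\le\sqrt{1-x(j)^2}$, so $\E\sum_jp_j(x_t)\le ne^{-\eta t/10}$. Markov's inequality gives the lemma.
\end{proof}

\subsection{The Potential in a Round}\label{sec:round}

Fix $a\in\R^n$ and $x\in(-1,1)^n$. Let $y$ attain the maximum in $\Psi_a(x)$, and put $\delta=y-x$. The derivative of $\kl(\cdot\|x(j))$ is infinite at $\pm1$, so $y$ lies in the open cube. The optimality condition is therefore
\begin{equation}\label{eq:opt}
a=\kappa(\lambda+G\delta),\qquad\text{where }\lambda(j)=\artanh y(j)-\artanh x(j).
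\end{equation}
Note that $y$ and $\delta$ do not depend on the randomness of the round, and that $\|\delta\|_\infty\le2$.

\begin{lemma}\label{lem:path}
If the step is accepted, then
\[
\Psi_a(x')-\Psi_a(x)\le\kappa\sqrt\eta\,\ip\delta g-\frac\kappa{2(1+2\rho)}\sum_j\delta(j)^2r(j)^2.
\]
\end{lemma}

\begin{proof}
For any $\tilde x\in(-1,1)^n$ and $\tilde y\in[-1,1]^n$, equation \eqref{eq:opt} gives
\[
\frac{\ip a{\tilde y}}\kappa-\mathcal I_{\tilde x}(\tilde y)
=\sum_j\big[\lambda(j)\tilde y(j)-\kl(\tilde y(j)\|\tilde x(j))\big]
+\Big[\ip{A\delta}{A\tilde y}-\tfrac12\|A(\tilde y-\tilde x)\|^2\Big].
\]
We maximize each bracket separately, using \eqref{eq:legendre}. This yields $\Psi_a(\tilde x)\le\kappa U(\tilde x)$, where
\[
U(\tilde x)=\sum_j\log\big(\cosh\lambda(j)+\tilde x(j)\sinh\lambda(j)\big)+\ip{G\delta}{\tilde x}+\tfrac12\|A\delta\|^2.
\]
When $\tilde x=x$, all the brackets are maximized at $\tilde y=y$. Thus $\Psi_a(x)=\kappa U(x)$.

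The addition formula for $\tanh$ gives
\[
\delta(j)=\frac{(1-x(j)^2)\sinh\lambda(j)}{\cosh\lambda(j)+x(j)\sinh\lambda(j)}.
\]
Substituting $x'=x+Dr$, with $D=D(x)$, we obtain
\[
U(x')-U(x)=\sum_j\log\big(1+\delta(j)r(j)\big)+\ip\delta{GDr}.
\]
Now $|\delta(j)r(j)|\le2\rho$, and $\log(1+s)\le s-s^2/(2(1+|s|))$ for $|s|<1$. The linear terms add up to $\ip\delta{(I+GD)r}=\sqrt\eta\ip\delta g$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:super}
We have $\E\,e^{\Psi_a(x')}\le e^{\Psi_a(x)}$.
\end{lemma}

\begin{proof}
Let $F$ be the exponential of the right-hand side in Lemma~\ref{lem:path}, regarded as a function of all $g\in\R^n$. A rejected step leaves the potential unchanged, so
\begin{equation}\label{eq:split}
\E\,e^{\Psi_a(x')-\Psi_a(x)}\le\E[F\one_{\mathcal R^c}]+\Pr[\mathcal R]=\E F+\E[(1-F)\one_{\mathcal R}].
\end{equation}
Put $\Delta=\kappa\eta\|\delta\|^2$ and $s=\eps\Delta/16$. We bound the two terms in turn.

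For the first, apply \eqref{eq:gauss} with $c=\kappa\sqrt\eta\,\delta$ and $M=B^TWB$, where $W$ is diagonal with entries
\[
w_j=\frac{\kappa\eta\,\delta(j)^2}{1+2\rho}\le4\eta.
\]
By Lemma~\ref{lem:matrix}(b) and the inequality $\log(1+t)\ge t/(1+t)$,
\[
\log\E F\le\frac{\kappa\Delta}2-\frac12\sum_j\log(1+\kappa_0w_j)
\le\frac\Delta2\left(\kappa-\frac{\kappa_0}{(1+2\rho)(1+4\eta)}\right).
\]
Both $2\rho$ and $4\eta$ are at most $\eps/4$. The expression in parentheses is thus at most $\kappa-\kappa_0(1-\eps/2)=-\kappa_0\eps/2\le-\eps/8$. Hence $\E F\le e^{-s}$.

For the second term, use $1-F\le-\log F$. The linear part of $\log F$ has mean zero on the symmetric event $\mathcal R$. By \eqref{eq:tail},
\[
\E[(1-F)\one_{\mathcal R}]\le\frac\kappa2\sum_j\delta(j)^2\,\E[r(j)^2\one_{\mathcal R}]\le\frac{\eps\Delta}{40}\le\frac s2.
\]
The same term is also at most $\Pr[\mathcal R]\le1/2$. Since $\min(s,1)/2\le1-e^{-s}$, the right-hand side of \eqref{eq:split} is at most $1$.
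\end{proof}

\subsection{The Last Step}

\begin{lemma}\label{lem:last}
Let $x\in(-1,1)^n$ satisfy $\sum_jp_j(x)\le\tau$, and let $X$ be obtained from $x$ by Step 3. Then $\E X=x$, and $\log\E\,e^{\ip aX}\le\Psi_a(x)$ for every $a\in\R^n$.
\end{lemma}

\begin{proof}
Write $p_j=p_j(x)$, $P=\sum_{j\ge1}p_j$ and $p_0=1-P$. We have $\E X(j)=z(j)(1-2p_j)=x(j)$, which is the first claim.

For a distribution $q$ on $\{0,\dots,n\}$, let $y_q(j)=z(j)(1-2q_j)$. This is the mean of the output if $J$ is drawn from $q$. The Gibbs variational principle gives
\[
\log\E\,e^{\ip aX}=\max_q\{\ip a{y_q}-\mathrm{KL}(q\|p)\}.
\]
It therefore suffices to show that $\kappa\,\mathcal I_x(y_q)\le\mathrm{KL}(q\|p)$ for every $q$.

Let $d(\alpha,\alpha')=\alpha\log(\alpha/\alpha')-\alpha+\alpha'$. Then $0\le d(\alpha,\alpha')\le(\alpha-\alpha')^2/\alpha'$. Put
\[
H=\sum_{j\ge1}d(q_j,p_j)\le\mathrm{KL}(q\|p),\qquad s=\sum_{j\ge1}|q_j-p_j|\le2.
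\]
Since $p_j\le1/2$,
\[
\kl(y_q(j)\|x(j))=d(q_j,p_j)+d(1-q_j,1-p_j)\le d(q_j,p_j)+2(q_j-p_j)^2.
\]
Also $\|A(y_q-x)\|\le2s$ by the triangle inequality. Together these give
\begin{equation}\label{eq:IH}
\mathcal I_x(y_q)\le H+4s^2.
\end{equation}

We now show that $s^2$ is small compared with $H$. The function $\phi(t)=(1+t)\log(1+t)-t$ is convex, and $d(q_j,p_j)=p_j\phi(q_j/p_j-1)$. Its second derivative is decreasing and $\phi(0)=\phi'(0)=0$, so $\phi(t)\ge\phi(|t|)$ for $t\ge-1$. Moreover $\phi(t)\ge(t/2)\log(1+t)$ for $t\ge0$. By Jensen's inequality,
\[
H\ge P\,\phi(s/P)\ge\frac s2\log\Big(1+\frac sP\Big)\ge\frac{s^2}4\log\Big(1+\frac2P\Big)\ge\frac{4s^2}\eps.
\]
The third inequality uses concavity of the logarithm and $s\le2$. The last uses $P\le e^{-16/\eps}$.

By \eqref{eq:IH}, we conclude that $\kappa\,\mathcal I_x(y_q)\le(1-\eps)(1+\eps)H\le\mathrm{KL}(q\|p)$.
\end{proof}

\subsection{Bounding Discrepancy}

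\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (iii) follows from Lemma~\ref{lem:time}, which also shows that $T$ is almost surely finite. Part (i) follows from optional stopping for $(x_t)$ and Lemma~\ref{lem:last}.

For (ii), Lemma~\ref{lem:super} shows that $e^{\Psi_a(x_t)}$ is a supermartingale. It is bounded by $e^{\|a\|_1}$. By Lemma~\ref{lem:last} and optional stopping,
\[
\E\,e^{\ip aX}\le\E\,e^{\Psi_a(x_T)}\le e^{\Psi_a(x_0)}.
\]
Take $a=A^Tu+b$, and maximize the two parts of the objective separately:
\[
\Psi_a(x_0)-\ip a{x_0}\le\max_{v\in\R^m}\Big\{\ip uv-\frac\kappa2\|v\|^2\Big\}
+\max_{y\in[-1,1]^n}\Big\{\ip b{y-x_0}-\kappa\sum_j\kl(y(j)\|x_0(j))\Big\}.
\]
The first maximum is $\|u\|^2/(2\kappa)$. By \eqref{eq:legendre}, the second is $\kappa\log\E\,e^{\ip b{X'-x_0}/\kappa}$. This proves \eqref{eq:main}.
\end{proof}

\subsection{Finite Precision}\label{sec:impl}

\begin{lemma}
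Fix $\eps$ and $c>0$. For rational inputs, a randomized Boolean algorithm of polylogarithmic depth and polynomial work samples a coloring whose law is within total variation distance $n^{-c}$ of a law satisfying parts (i) and (ii) of Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
The proof above allows Step 3 to be applied at any almost surely finite stopping time at which $\sum_jp_j\le\tau$. Consider the variant that always performs at least $t^*=O(\log^2(2n))$ rounds. By the proof of Lemma~\ref{lem:time}, we can choose $t^*$ so that it performs exactly $t^*$ rounds, except with probability $n^{-c}/2$.

Simulate these rounds with $\ell$-bit approximations to $\eta$, the Gaussians and the iterates, clipping the iterates to the cube. The linear systems are solved over the rationals, which is in $\mathsf{NC}$ \cite{Csa76,BCP83}.

The formula $B(x)=(I+GD(x))^{-1}$ extends to the closed cube. There $\|B(x)\|\le1+\|G\|\le n+1$, because $B=I-G\Sigma$ and $\|\Sigma\|\le1$. The resolvent identity gives
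\[
\|B(x)-B(\tilde x)\|\le2n(n+1)^2\|x-\tilde x\|_\infty.
\]
Outside an event of negligible probability, all the Gaussian vectors have norm at most $\operatorname{poly}(n)$. So, while the exact and simulated walks make the same acceptance decisions, their distance grows by a factor of at most $\operatorname{poly}(n)$ per round. It stays below $\xi=2^{-\ell}(2n)^{O(t^*)}$.

A decision can differ only if some $|r(j)|$ is within $\operatorname{poly}(n)\,\xi$ of $\rho$. This has probability at most $\operatorname{poly}(n)\,\xi$, since $r(j)$ is Gaussian with variance at least $\eta/4$. At the end, the vector $z$ is the same in both walks, and each probability in Step 3 differs by $O(\xi)$. Taking $\ell=O(\log^3(2n))$ suffices.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Convex Bodies}

\begin{proof}[Proof of Corollary~\ref{cor:body}]
Here $\kappa=1/8$, so $Y=A(X-x_0)$ is $\sqrt8$-subgaussian. For symmetric $K$, Theorem~\ref{thm:tal} and Markov's inequality give $\Pr[\|Y\|_K\le2C\sqrt8]\ge1/2$. If $\gamma_m(K)\ge3/4$, apply this to $K\cap(-K)$, which has Gaussian measure at least $1/2$.
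\end{proof}

The algorithm reads only the Gram matrix $G$ and never queries $K$.

\subsection{Concentration in All Directions}

\begin{proof}[Proof of Corollary~\ref{cor:chernoff}]
Let $Z'=(\one+X')/2$. For $\theta>0$, apply \eqref{eq:main} with $u=0$ and $b=\theta w/2$. The centering terms cancel, and we get
\[
\log\E\,e^{\theta\ip wZ}\le\kappa\log\E\,e^{\theta\ip w{Z'}/\kappa}\le\kappa\mu\,(e^{\theta/\kappa}-1).
\]
Markov's inequality with $\theta=\kappa\log(1+t)$ gives the tail bound.

For the covariance, replace $(u,b)$ by $(\theta u,\theta b)$ in \eqref{eq:main} and let $\theta\to0$. This gives
\[
\operatorname{Var}\ip{A^Tu+b}X\le\kappa^{-1}\big(\|u\|^2+b^TD_0b\big).
\]
Given $a$, put $y=(D_0^{-1}+G)^{-1}a$, $u=Ay$ and $b=D_0^{-1}y$. Then $A^Tu+b=a$, and the right-hand side equals $\kappa^{-1}a^T(D_0^{-1}+G)^{-1}a$.
\end{proof}

\subsection{Choosing One Vector from Each Set}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
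We use the bit-by-bit reduction of \cite{LSV86,BDGL18}. For $\ell=L,\dots,1$, suppose that all probabilities are multiples of $2^{-\ell}$. In each $S_i$, an even number of them are odd multiples. Pair up the corresponding vectors within $S_i$.

For each pair $(s,s')$, form the vector $(s-s')/2$, which has norm at most one. Color all these vectors using Theorem~\ref{thm:main} with $x_0=0$, $\beta=1$ and $\eps=1/2$. According to its sign, move probability $2^{-\ell}$ from one member of each pair to the other. All probabilities remain nonnegative, keep their expectations, and become multiples of $2^{-(\ell-1)}$.

Conditional on the earlier levels, the change in the sum of the means is $2^{1-\ell}\sqrt8$-subgaussian. After the last level each distribution is a point mass. Multiplying the conditional moment bounds shows that the total change is subgaussian with $\sigma^2\le8\sum_{\ell\ge1}4^{1-\ell}=32/3$.
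\end{proof}

\section{Conclusion and Open Questions}\label{sec:open}

The subgaussian form of Banaszczyk's theorem can be realized in polylogarithmic depth, together with the concentration of independent rounding. We leave three questions open.

The first concerns the balancing criterion of Guo, Fang and Lu \cite{GFL26a}. It applies to convex bodies that support a density with small directional total variation, even when their Gaussian measure is exponentially small. We do not know a polynomial-time algorithm for it with a general body given by an oracle. One could replace $\frac12\|Ax\|^2$ in our walk by a barrier for the body. The difficulty is that the diagonal of the Hessian is then unbounded, so \eqref{eq:minor} fails.

The second concerns prefix sums. The sampler of \cite{Ade26} makes every prefix $O(1)$-subgaussian, whereas ours controls only the total. Can the prefix guarantee be obtained in polylogarithmic depth?

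Finally, our work bound is that of dense linear algebra. Is there a subgaussian sampler with both polylogarithmic depth and nearly linear work?

\end{document}
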